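\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\hhat}{\hat h}
\newcommand{\Uhat}{\hat U}
\newcommand{\Kbar}{\bar K}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Kab}{K^{\ab}}
\newcommand{\Kv}{K^{(v)}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\e}{\epsilon}
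\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[A relative Lehmer bound on abelian varieties]
{A relative Lehmer bound on abelian varieties with exponent independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and let $P$ be a nontorsion point of degree $D$ over $\Kab$. Baker and Silverman bounded the canonical height $\hhat(P)$ from below when $D=1$. We prove that $\hhat(P)\ge CD^{-4}$ for all $D$, provided that each geometrically simple factor of $A$ either has complex multiplication or fails to have potentially good reduction at some place. For $g\ge2$ this improves Masser's exponent $2g+1$, even if $D$ is replaced by the degree over $K$. For the remaining abelian varieties we obtain the exponent $4g+2+\e$.
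\end{abstract}

\maketitle

\section*{Introduction}

Call a simple abelian variety over $\bar\QQ$ \emph{exceptional} if it has potentially good reduction at every finite place and does not have complex multiplication. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $A$ be an abelian variety over a number field $K$, and let $\hhat$ be the canonical height attached to a symmetric ample line bundle $\Lcal$. For $P\in A(\Kbar)$ write $D=[\Kab(P):\Kab]$.
\begin{enumerate}
\item[\upshape(a)] If no simple factor of $A_{\Kbar}$ is exceptional, there is a constant $C=C(A,K,\Lcal)>0$ such that
\[
 \hhat(P)\ge C D^{-4}\quad\text{for all nontorsion $P\in A(\Kbar)$.}
\]
\item[\upshape(b)] Otherwise, let $g_0$ be the largest dimension of an exceptional factor. For every $\e>0$ there is a constant $C=C(A,K,\Lcal,\e)>0$ such that
\[
 \hhat(P)\ge C D^{-4g_0-2-\e}\quad\text{for all nontorsion $P\in A(\Kbar)$.}
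\]
\end{enumerate}
\end{theorem}

The case $D=1$ is the theorem of Baker and Silverman \cite[Theorem~0.1]{BS}. The principal point here is part (a), in which the exponent is an absolute constant. It rests on a sharper estimate over a much larger field. For a finite place $v$ of $K$, let $\Kv$ be the maximal algebraic extension of $K$ in which $v$ is unramified.

\begin{theorem}\label{thm:bad}
Let $A/K$ be geometrically simple of dimension $g$, and suppose that $A$ does not have potentially good reduction at $v$. Put $\Omega=\Kab\Kv$. There is a constant $C=C(A,K,\Lcal)>0$ such that every nontorsion point $P\in A(\Kbar)$ satisfies
\[
 \hhat(P)\ge C\,(D\log 3D)^{-4+\frac{2}{g+1}},\qquad D=[\Omega(P):\Omega].
\]
\end{theorem}

A single place of toric rank one is enough, however large $g$ may be.

These results belong to the relative Lehmer problem, which began with the work of Amoroso--Dvornicich \cite{AD} and Amoroso--Zannier \cite{AZ} on the multiplicative group. For abelian varieties, the natural common strengthening of \cite{BS} and of the conjecture of David and Hindry \cite{DH} is the following; compare \cite{Ca,Ra}.

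\begin{conjecture}\label{conj}
If $A/K$ is geometrically simple of dimension $g$, then there is a constant $c>0$ such that
$\hhat(P)\ge c\,[\Kab(P):\Kab]^{-1/g}$ for all nontorsion $P\in A(\Kbar)$.
\end{conjecture}

Table~\ref{table} lists the closest earlier bounds for a geometrically simple $A$ of dimension $g$. Constant factors and factors $D^{-\e}$ are omitted. Since the degree over $\Omega$ is at most the degree over $K$, Theorem~\ref{thm:bad} improves Masser's exponent for every $g\ge2$. A dynamical analogue of the case $D=1$ was recently found by Ferraguti and Pagano \cite{FP}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}\hline
Bound & $D$ taken over & Restrictions & Reference\\ \hline\hline
$D^{-2g-1}$ & $K$ & none & Masser \cite{Ma}, see \cite{GR}\\ \hline
$D^{-15/8}$ & $K$ & $g=1$, $j$ nonintegral & David \cite{Da}\\ \hline
$D^{-1}$ & $K$ & $g=1$, a supersingular place & Mello \cite{Me}\\ \hline
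$1$ & $\Kab$ & $D=1$ & Baker--Silverman \cite{BS}\\ \hline
$D^{-1}$ & $\Kab$ & $g=1$, CM & Ratazzi \cite{Ra}\\ \hline
$D^{-1/g}$ & $K(A_\tors)$ & CM & Carrizosa \cite{Ca}\\ \hline
\end{tabular}
\smallskip
\caption{Earlier lower bounds for $\hhat(P)$}\label{table}
\end{table}

The idea of the proof is as follows. A point of small height has to be ramified at most places above $v$, since otherwise too many conjugates of a fixed multiple would lie in the identity component. Ramification produces a difference $Q$ of two conjugates such that, at a controlled proportion of places, a small multiple of $Q$ lies in the formal group. At such a place the multiples of $Q$ behave like points on a few \emph{curves}. An interpolation determinant of size $N$ formed with them therefore has valuation of order $N^2$, where arbitrary points of the formal group would give only $N^{1+1/g}$. This removes the dimension from the exponent.

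Several ingredients are borrowed. Applying a zero estimate to the multiples of a point is Masser's method. Places of bad reduction were used for elliptic curves in \cite{HS,Da,Ba}, and in higher dimension by Gubler \cite{Gu1} and Looper \cite{Lo}. Our bases of small sections are modelled on those of \cite{Ba2,Lo}, and Proposition~\ref{prop:global}(b) is close in spirit to \cite{Lo}. The finite difference expansion in Lemma~\ref{lem:det} is familiar from $p$-adic interpolation, as in \cite{Po}. The use of a high ramification group of an abelian extension comes from \cite{AD,AZ}. The Frobenius polynomial and the correction by a torsion point in Section~\ref{sec:good} come from \cite{BS}.

We do not prove Conjecture~\ref{conj}, and we have not been able to remove the hypothesis in Theorem~\ref{thm:main}(a). Proposition~\ref{prop:abs} shows that, for the degree over $K$, the only points that escape a bound with an absolute exponent are those having an everywhere unramified multiple.

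\section{Notation}

The following notation is in force throughout.

\begin{itemize}
\item $G=\Gal(\Kbar/K)$. For each place $v$ of $K$ we fix an embedding of $\Kbar$ into $\CC_v$, the completed algebraic closure of $K_v$. The absolute value $|\cdot|_v$ extends the usual one on $\QQ_v$, and $n_v=[K_v:\QQ_v]/[K:\QQ]$.
\item For a finite place $v$, we write $p$ and $q$ for the characteristic and the order of the residue field, $\varpi$ for a uniformizer of $K_v$, and $\ord$ for the valuation on $\CC_v$ with $\ord\varpi=1$. Thus
\begin{equation}\label{eq:weight}
 -n_v\log|\varpi|_v=\frac{\log q}{[K:\QQ]}\ge\frac{\log 2}{[K:\QQ]}.
\end{equation}
\item $\Ocal$ is the valuation ring of $\CC_v$, $k$ is the maximal unramified extension of $K_v$, and $I=\Gal(\Kbar_v/k)\subset G$ is the inertia group.
\item $\Av_Qf$ is the mean of a function $f$ over the orbit $GQ$ of $Q\in A(\Kbar)$.
\item $\mu(\delta)=\delta/\log(2/\delta)$ for $0<\delta\le1$.
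\item Constants, including those implied by $\ll$ and $\gg$, depend only on $A$, $K$ and $\Lcal$ unless the contrary is indicated.
\end{itemize}

Fix an isomorphism $[2]^*\Lcal\cong\Lcal^4$. At each place $v$ let $\|\cdot\|_v$ be the canonical metric on $\Lcal$, for which this isomorphism is an isometry \cite{Zh}. If $F/K$ is finite Galois, $Q\in A(F)$, and $\xi$ is a nonzero $F$-rational vector in the fibre of $\Lcal$ at $Q$, then
\begin{equation}\label{eq:height}
 \hhat(Q)=-\sum_v\frac{n_v}{[F:K]}\sum_{\gamma\in\Gal(F/K)}\log\|\gamma\xi\|_v .
\end{equation}

\begin{remark}\label{rem:av}
Let $Y$ be a nonempty finite $G$-set and $\iota:Y\to A(\Kbar)$ an equivariant map. Splitting $Y$ into orbits shows that for some $Q\in\iota(Y)$, the number $\Av_Qf$ is at least the mean of $f\circ\iota$ over $Y$. We shall often take $\iota(x,y)=y-x$ with $x,y\in GP$, and then $\hhat(Q)\le4\hhat(P)$.
\end{remark}

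\section{Two reduction steps}

\begin{proposition}\label{prop:red}
In proving Theorems~\ref{thm:main} and~\ref{thm:bad} we may replace $K$ by a finite extension, $A$ by an isogenous variety, and $\Lcal$ by any symmetric ample line bundle. We may also suppose that $A$ is geometrically simple.
\end{proposition}

\begin{proof}
If $K'/K$ is finite and $v'\mid v$, then $\Kab\subset K'^{\,\ab}$ and $\Kv\subset K'^{(v')}$, so passing to $K'$ does not increase $D$. For a homomorphism $\psi:A\to A'$ and a symmetric ample $\Lcal'$ on $A'$ we have $\hhat_{\Lcal'}\circ\psi\le n\hhat_\Lcal$ as soon as $\Lcal^n\otimes\psi^*\Lcal'^{-1}$ is ample. Finally, over a finite extension there is an isogeny $(\psi_i):A\to\prod A_i$ with geometrically simple $A_i$. If $P$ is nontorsion then so is some $\psi_iP$, and its degree is at most that of $P$.
\end{proof}

Accordingly, from now on $A$ is geometrically simple of dimension $g$ and has split semistable reduction at every finite place, and $\Lcal$ defines a projectively normal embedding. If $A$ has complex multiplication, we assume that $\End_K(A)$ is the maximal order of a CM field of degree $2g$.

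Let $\Omega/K$ be a Galois extension, let $H=\Gal(\Kbar/\Omega)$, and let $P\in A(\Kbar)$. We call the $H$-orbits in $GP$ \emph{blocks}. They are permuted transitively by $G$, and each has $D=[\Omega(P):\Omega]$ elements. We say that $P$ is \emph{reduced} over $\Omega$ if no two distinct points of one block differ by a torsion point.

\begin{lemma}\label{lem:reduced}
Let $f$ be a positive function such that $f(D)/D^2$ is nondecreasing. If $\hhat(P)\ge1/f([\Omega(P):\Omega])$ holds for all reduced nontorsion points, then it holds for all nontorsion points.
\end{lemma}

\begin{proof}
Let $H'$ be the group of $\gamma\in H$ with $\gamma P-P$ torsion, let $n=\#H'P$, and let $P'$ be the sum of the points of $H'P$. Then $P'-nP$ is torsion. Hence $H'$ is the stabilizer in $H$ both of $P'$ and of its class modulo torsion. So $P'$ is reduced of degree $D/n$, and
$\hhat(P)=\hhat(P')/n^2\ge1/(n^2f(D/n))\ge1/f(D)$.
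\end{proof}

\section{Local estimates at a finite place}

Fix a finite place $v$ and let $r\ge0$ be the toric rank of $A$ at $v$. We recall Raynaud's uniformization; see \cite[\S\S1, 6]{BL}, and \cite[\S4]{Gu2} for the metric.

There is an extension $0\to\GG_m^r\to\Ecal\to\Bcal\to0$ over the ring of integers of $K_v$, where $\Bcal$ is an abelian scheme of dimension $g-r$. Let $\beta:E\to B$ be the projection of generic fibres. The valuation on the torus extends to a homomorphism $\val:E(\CC_v)\to\QQ^r$ with kernel $\Ecal(\Ocal)$. There is an analytic quotient map $\theta:E\to A$ over $K_v$. Its kernel lies in $E(K_v)$ and is mapped by $\val$ isomorphically onto a subgroup of $\ZZ^r$ of finite index $\nu$. The map $E(F)\to A(F)$ is surjective for every finite extension $F/K_v$. Finally, over $\CC_v$ we have $\theta^*\Lcal\cong\beta^*\Mcal$ for an ample line bundle $\Mcal$ on $\Bcal_\Ocal$, and
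\begin{equation}\label{eq:metric}
 \theta^*\|\cdot\|_v=|\varpi|_v^{\phi\circ\val}\cdot\beta^*\|\cdot\|_\Mcal .
\end{equation}
Here $\|\cdot\|_\Mcal$ is the model metric, and $\phi(w)=\phi_2(w)+\langle\phi_1,w\rangle$ is the sum of a quadratic form and a linear form, both with rational coefficients. When $r=0$ we simply have $E=B=A$.

We regard $U=\Ecal(\Ocal)$ as a subgroup of $A(\CC_v)$ by means of $\theta$. Let $\Uhat\subset U$ be the kernel of reduction. Parameters $z_1,\dots,z_g$ of the formal group of $\Ecal$ identify $\Uhat$ with the open unit polydisc. For $x\in\Uhat$ put
\[
 \lambda(x)=\min\{1,\ord z_1(x),\dots,\ord z_g(x)\},
\]
and put $\lambda(x)=0$ for all other $x\in A(\CC_v)$. The quantity that governs our estimates is
\[
 \rho(x)=\rho_v(x)=\max_{n\ge1}\frac{\lambda(nx)}{n}.
\]

\begin{lemma}\label{lem:inertia}
Let $x\in A(\Kbar)$ and $\tau\in I$. Put $e=\#Ix$, and let $\pi$ be a uniformizer of $k(x)$.
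\begin{enumerate}
\item[\upshape(a)] $\tau x-x\in U$ and $\lambda(\tau x-x)\ge\min\{1,\ord(\tau\pi/\pi-1)\}$.
\item[\upshape(b)] $\rho(\tau x-x)\ge1/e^2$. If $r=0$, then $\lambda(\tau x-x)\ge1/e$.
\item[\upshape(c)] If $e=1$, then $\nu x\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The extension $k(x)/k$ is totally ramified of degree $e$, with ring of integers $\Ocal_k[\pi]$. Write $E$ multiplicatively. Since $\Bcal$ is proper and $\GG_m^r$-torsors over a local ring are trivial, $x$ lifts to a point $\pi^au$ with $a\in\ZZ^r$ and $u\in\Ecal(\Ocal_k[\pi])$. Then $\tau x-x$ lifts to
\[
 (\tau\pi/\pi)^a\cdot(\tau u/u)\in\Ecal(\Ocal).
\]
The second factor is trivial modulo $\tau\pi-\pi$, and
\[
 \ord(\tau\pi-\pi)=1/e+\ord(\tau\pi/\pi-1).
\]
This proves (a), and (b) for $r=0$. As $\pi^e/\varpi$ is a unit, $ex$ lifts to $\varpi^au'$ with $u'\in\Ecal(\Ocal_k[\pi])$. So $e(\tau x-x)$ lifts to $\tau u'/u'$, whence $\lambda(e(\tau x-x))\ge1/e$. This gives (b). In (c), the vector $\val(\pi^{\nu a}u^\nu)=\nu a$ lies in $\val(\ker\theta)$.
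\end{proof}

For $d\ge1$ let $N=\dim H^0(A,\Lcal^d)$, so that $d^g\le N\ll d^g$.

\begin{lemma}\label{lem:det}
Let $s_1,\dots,s_N\in H^0(A,\Lcal^d)$ satisfy $\|s_i\|_v\le S$ on $A(\CC_v)$, and let $m_1,\dots,m_N\ge0$ be integers. For $x\in A(\CC_v)$ put
\[
 \Delta(x)=\det\bigl(s_i(m_jx)\bigr)_{i,j}\in\bigotimes_{j}\Lcal^d|_{m_jx}.
\]
\begin{enumerate}
\item[\upshape(a)] $\|\Delta(x)\|_v\le S^N|\varpi|_v^{N(N\rho(x)-1)/2}$.
\item[\upshape(b)] Suppose that $r\ge1$. There are constants $c>0$ and $d_0$ such that $\|\Delta(x)\|_v\le S^N|\varpi|_v^{cdN}$ whenever $d\ge d_0$ and $x\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $\rho(x)=\lambda(R)/n>0$, where $R=nx\in\Uhat$. For $0\le a<n$, the coset $ax+\Uhat$ lifts to a coset in $E$ on which $\val$ is constant and which maps into one residue class of $\Bcal$. By \eqref{eq:metric}, $\Lcal^d$ has an analytic trivialization of norm $1$ on it. In this trivialization $z\mapsto s_i(ax+z)$ is bounded by $S$ on the open unit polydisc. It is therefore a power series $f_{i,a}$ all of whose coefficients are bounded by $S$.

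Let $(\nabla f)(z)=f(z\oplus R)-f(z)$, where $\oplus$ is the formal group law. Coefficientwise, $z\oplus R$ is congruent to $z$ modulo the coordinates of $R$. So the coefficients of $\nabla^lf_{i,a}$ are bounded by $S|\varpi|_v^{l\lambda(R)}$. If $m_j=a+tn$, Newton's formula expresses the $j$th column of our matrix as
\[
 \bigl(f_{i,a}(tR)\bigr)_i=\sum_{l=0}^{t}\binom tl\mathbf b_{a,l},
 \qquad \mathbf b_{a,l}=\bigl((\nabla^lf_{i,a})(0)\bigr)_i .
\]
Expand $\Delta(x)$ by multilinearity. In a nonzero term, the pairs $(a,l)$ chosen in the $N$ columns are distinct. If $N_a$ of the $m_j$ are congruent to $a$ modulo $n$, the chosen values of $l$ add up to at least
\[
 \sum_a\binom{N_a}{2}\ge\frac N2\Bigl(\frac Nn-1\Bigr).
\]
The claim follows from the ultrametric inequality and $\lambda(R)\le1$.

(b) Let $s$ be one of the $s_i$. On the $\GG_m^r$-torsor $E\to B$ it has a Laurent expansion $\theta^*s=\sum_{\chi\in\ZZ^r}s_\chi$, in which the torus acts on $s_\chi$ through the character $\chi$. The term $s_\chi$ lies in the space $V_\chi$ of sections of a twist of $\Mcal^d$ by an element of $\Pic^0(B)$, and $\dim V_\chi=d^{g-r}h^0(B,\Mcal)$.

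Let $y\in U$ and $w\in\QQ^r$. Apply Cauchy's inequality to the Laurent series $t\mapsto\theta^*s(ty)$ on the set $\val t=w$. With \eqref{eq:metric} this gives
\[
 \|s_\chi(y)\|_\Mcal\le S|\varpi|_v^{-\langle\chi+d\phi_1,w\rangle-d\phi_2(w)}.
\]
Choose an integer $C_1\ge1$ with $\phi_2(w)\le C_1|w|^2$ for all $w$, and take $w=-(\chi+d\phi_1)/(2C_1d)$. The exponent is then at least $|\chi+d\phi_1|^2/(4C_1d)$.

Now write $\theta^*s_i=s_i'+s_i''$, where $s_i'$ consists of the terms with $|\chi+d\phi_1|\le\eta d$. On $U$ the norm of $s_i'$ is at most $S$, and that of $s_i''$ is at most $S|\varpi|_v^{\eta^2d/(4C_1)}$. For $d\ge1/\eta$, all the $s_i'$ lie in a space of dimension at most $(3\eta)^rd^gh^0(B,\Mcal)$. Since $r\ge1$, we may fix $\eta>0$ so that this is at most $N/2$. All the points $m_jx$ lie in $U$, and when $\Delta(x)$ is expanded by rows, each nonzero term involves at least $N/2$ of the $s_i''$. We may thus take $c=\eta^2/(8C_1)$.
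\end{proof}

\section{From local proximity to a global height bound}

To apply Lemma~\ref{lem:det} we need small sections and a nonzero determinant.

\begin{lemma}\label{lem:basis}
There are constants $c_u\ge0$, indexed by the places $u$ of $K$ and almost all zero, such that for every $d\ge1$ the space $H^0(A,\Lcal^d)$ has a $K$-basis of sections $s$ with $\|s\|_u\le(2d)^{c_u}$ on $A(\CC_u)$ for all $u$.
\end{lemma}

\begin{proof}
Let $\Scal$ be a union of bases of $H^0(A,\Lcal^j)$ for $1\le j\le g+1$, and let $x_0,\dots,x_n$ be the basis for $j=1$. The sections in $\Scal$ have norm at most $C_u$ for some $C_u\ge1$, with $C_u=1$ for almost all $u$. As the metrics are canonical, the same bounds hold for their pullbacks by powers of $[2]$.

If $d>g+1$, let $l$ be maximal with $(g+1)4^l<d$. Let $f:A\to\PP^n$ be the finite map given by the sections $[2^l]^*x_i$ of $\Lcal^{4^l}$, and put $\Fcal=f_*\Lcal^{d-4^l}$. For every $i\ge1$ we have
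\[
 H^i(\PP^n,\Fcal(-i))=H^i\bigl(A,\Lcal^{d-(i+1)4^l}\bigr)=0,
\]
because the line bundle is ample when $i\le g$. So $\Fcal$ is $0$-regular, and \cite[Lecture~14]{Mu} yields
\[
 H^0(A,\Lcal^d)=\sum_i\,[2^l]^*x_i\cdot H^0(A,\Lcal^{d-4^l}).
\]
Here $4^l\ge d/(4g+4)$. Iterating, we find that $H^0(A,\Lcal^d)$ is spanned by products of $O(\log2d)$ factors, each of which is an element of $\Scal$ or its pullback by a power of $[2]$. We select a basis from these products.
\end{proof}

\begin{lemma}\label{lem:zero}
There is an integer $c_0\ge1$ with the following property. If the order of $Q\in A(\Kbar)$ is infinite or at least $c_0d^g$, then no nonzero section of $\Lcal^d$ over $\Kbar$ vanishes at all the points $mQ$ with $0\le m\le gc_0d^g$.
\end{lemma}

\begin{proof}
Philippon's zero estimate \cite[Th\'eor\`eme~2.1]{Ph} implies the following. Suppose that $\Sigma\subset A(\Kbar)$ is a finite set containing $0$, and that a nonzero section of $\Lcal^d$ vanishes at all sums of $g$ elements of $\Sigma$. Then there is a proper abelian subvariety $A'$ with $\#\bigl((\Sigma+A')/A'\bigr)\ll d^{g-\dim A'}$. In our case $A'=0$. Taking $\Sigma=\{mQ:0\le m<c_0d^g\}$ with $c_0$ large gives a contradiction.
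\end{proof}

\begin{proposition}\label{prop:global}
Let $v$ be a finite place, let $Q\in A(\Kbar)$, and let $0<\delta\le1$.
\begin{enumerate}
\item[\upshape(a)] If $Q$ is nontorsion and $\Av_Q\rho_v\ge\delta$, then
\[
 \hhat(Q)\gg\mu(\delta)^{2+1/g},
\]
with a constant independent of $v$.
\item[\upshape(b)] Suppose that $r\ge1$ and that a proportion at least $\delta$ of the points of $GQ$ lie in $U$. If $Q$ is nontorsion, then
\[
 \hhat(Q)\gg\mu(\delta)^{2g+1}.
\]
If $Q$ is torsion, then its order is $\ll\mu(\delta)^{-g}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d\ge1$, and suppose that the order of $Q$ is infinite or at least $c_0d^g$. Take the basis $s_1,\dots,s_N$ of Lemma~\ref{lem:basis}. By Lemma~\ref{lem:zero} there are integers $0\le m_j\le gc_0d^g$ with $\Delta(Q)\ne0$. We have $\gamma\Delta(Q)=\Delta(\gamma Q)$ for $\gamma\in G$, so \eqref{eq:height} gives
\[
 -\sum_un_u\Av_Q\log\|\Delta\|_u=d\sum_jm_j^2\,\hhat(Q)\ll Nd^{2g+1}\hhat(Q).
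\]
At each place $u$ we have $\log\|\Delta\|_u\le Nc_u\log2d$, with an extra term $\log N!\ll N\log 2d$ if $u$ is archimedean. At $v$ we use Lemma~\ref{lem:det} instead, together with \eqref{eq:weight}.

In case (a), division by $N$ leads to
\[
 d^g\delta\le C_2\bigl(\log2d+d^{2g+1}\hhat(Q)\bigr),
\]
with $C_2$ independent of $v$. Indeed, this is trivial if $N\delta<2$, and otherwise $N\delta-1\ge N\delta/2$. Choose $d=\lceil(C_3/\mu(\delta))^{1/g}\rceil$, where the constant $C_3$ is so large that $d^g\delta\ge2C_2\log2d$. Then $\hhat(Q)\ge d^{-2g-1}\log2$, as required.

In case (b) we obtain, for $d\ge d_0$,
\[
 d\delta\le C_2\bigl(\log2d+d^{2g+1}\hhat(Q)\bigr).
\]
The choice $d=\lceil C_3/\mu(\delta)\rceil$ with $C_3$ large again gives $\hhat(Q)\ge d^{-2g-1}\log2$. This is the assertion for nontorsion $Q$. For torsion $Q$ it is absurd, so the order of $Q$ is less than $c_0d^g$.
\end{proof}

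\section{Bad reduction: the case of a base field unramified at $v$}

\begin{theorem}\label{thm:unram}
Suppose that $A$ has bad reduction at $v$. If $P\in A(\Kbar)$ is nontorsion and $D=[\Kv(P):\Kv]$, then
\[
 \hhat(P)\gg(D\log3D)^{-\frac{4g+2}{g+1}}.
\]
\end{theorem}

\begin{proof}
Let $H=\Gal(\Kbar/\Kv)$, which contains $I$. By Lemma~\ref{lem:reduced} we may take $P$ reduced over $\Kv$. Put $X=GP$ and
\[
 Y=\{(x,y):x\in X,\ y\in Hx,\ y\ne x\}.
\]
This is a $G$-set with $\#Y\le D\,\#X$, and $y-x$ is nontorsion for each $(x,y)\in Y$. Write $e_x=\#Ix\le D$, and set
\[
 e_*=(D\log3D)^{\frac{g-1}{g+1}}.
\]
At least a third of the points $x\in X$ fall under the same one of the following three cases.

\emph{Case 1: $e_x=1$.} By Lemma~\ref{lem:inertia}(c), at least a third of the conjugates of $\nu P$ lie in $U$. Proposition~\ref{prop:global}(b) gives $\hhat(P)\gg1$.

\emph{Case 2: $1<e_x\le e_*$.} For each such $x$, Lemma~\ref{lem:inertia}(b) shows that
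\[
 \sum_{y\in Ix,\ y\ne x}\rho(y-x)\ge\frac{e_x-1}{e_x^2}\ge\frac1{2e_*}.
\]
By Remark~\ref{rem:av}, some $Q=y-x$ with $(x,y)\in Y$ has $\Av_Q\rho\ge1/(6e_*D)$. Proposition~\ref{prop:global}(a) gives
\[
 \hhat(P)\gg(e_*D\log3D)^{-\frac{2g+1}{g}}=(D\log3D)^{-\frac{4g+2}{g+1}}.
\]

\emph{Case 3: $e_x>e_*$.} For each such $x$, Lemma~\ref{lem:inertia}(a) provides $e_x-1\ge e_*/2$ pairs $(x,y)\in Y$ with $y-x\in U$. By Remark~\ref{rem:av}, some $Q=y-x$ with $(x,y)\in Y$ has a proportion at least $e_*/(6D)$ of its conjugates in $U$. Proposition~\ref{prop:global}(b) gives
\[
 \hhat(P)\gg\Bigl(\frac{e_*}{D\log3D}\Bigr)^{2g+1}=(D\log3D)^{-\frac{4g+2}{g+1}}.\qedhere
\]
\end{proof}

\section{Ramification in the abelian part}\label{sec:ab}

In this section $v$ is any finite place, $\Omega$ is $\Kab$ or $\Kab\Kv$, and $H=\Gal(\Kbar/\Omega)$. Let $P$ be a nontorsion point that is reduced and of degree $D$ over $\Omega$, and let $X=GP$.

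The image of $I$ in $G/H$ is central, because $I$ acts trivially on $\Kv$. So $I$ permutes the blocks through a finite group $\Gamma=\Gamma(P)$ that commutes with $G$ and hence acts freely. An element of $I$ that fixes $K_v^{\ab}$ lies in $H$. Thus $\Gamma=\Gal(k_0/k)$ for a field $k_0\subset K_v^{\ab}$, and $k_0\subset k(x)$ for every $x\in X$. We shall show that $\hhat(P)$ cannot be small when $\Gamma$ is large.

\begin{lemma}\label{lem:herbrand}
Let $b\ge1$ be an integer with $\#\Gamma>qb$. There is a uniformizer $\pi_0$ of $k_0$ such that more than $b$ elements $z\in\Gamma$ satisfy
\[
 \ord(z\pi_0/\pi_0-1)\ge\frac1{qb}.
\]
\end{lemma}

\begin{proof}
Write $k_0=kF$ with $F/K_v$ finite abelian. Then $\Gamma$ is the inertia group of $F/K_v$, and we take for $\pi_0$ a uniformizer of $F$. By local class field theory \cite[Chapter~XV, \S2]{Se1}, the upper ramification group $\Gamma^t$ is the image of the $i$th unit group of $K_v$ for $i-1<t\le i$. In particular $[\Gamma^i:\Gamma^{i+1}]\le q$.

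Let $i$ be the largest integer with $\#\Gamma^i>b$. Then $\#\Gamma^i\le qb<\#\Gamma$, so $i\ge1$. In the lower numbering $\Gamma^i=\Gamma_j$, where
\[
 j=\int_0^i[\Gamma:\Gamma^t]\,dt\ge[\Gamma:\Gamma^i]\ge\frac{\#\Gamma}{qb}.
\]
Every $z\in\Gamma_j$ has $\ord(z\pi_0/\pi_0-1)\ge j/\#\Gamma$.
\end{proof}

We say that $z\in\Gamma$ is \emph{degenerate} if, for more than half of the points $x\in X$, there is some $y\in Ix\cap zHx$ such that $y-x$ is torsion.

\begin{proposition}\label{prop:wild}
Suppose that at most $b$ elements of $\Gamma$ are degenerate, and that $\#\Gamma>qb$. Then
\[
 \hhat(P)\gg\mu\Bigl(\frac1{2qbD}\Bigr)^{2+1/g},
\]
with a constant independent of $v$ and $b$.
\end{proposition}

\begin{proof}
Choose a nondegenerate $z$ among the elements given by Lemma~\ref{lem:herbrand}. For $x\in X$, let $\pi$ be a uniformizer of $k(x)$, and let $f$ be its minimal polynomial over $k_0$. As $\tau$ runs over the elements of $I$ above $z$, the rule $\tau x\mapsto\tau\pi$ is a bijection from $Ix\cap zHx$ to the set of roots of $zf$. The coefficients of $f$ lie in $\Ocal_k[\pi_0]$, so
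\[
 \prod_{\tau x}(\pi-\tau\pi)=(zf-f)(\pi)\equiv0\pmod{z\pi_0-\pi_0}.
\]
Since $\deg f\cdot\ord\pi=\ord\pi_0$, it follows that
\[
 \sum_{\tau x}\ord(\tau\pi/\pi-1)\ge\ord(z\pi_0/\pi_0-1)\ge\frac1{qb}.
\]
Lemma~\ref{lem:inertia}(a) now gives
\begin{equation}\label{eq:mass}
 \sum_{y\in Ix\cap zHx}\rho(y-x)\ge\frac1{qb}.
\end{equation}

Let $Y$ be the set of pairs $(x,y)$ with $x\in X$, $y\in zHx$, and $y-x$ nontorsion. It is stable under $G$, because $z$ commutes with $G$, and $\#Y\le D\,\#X$. As $z$ is nondegenerate, for at least half of the points $x$ all the pairs in \eqref{eq:mass} belong to $Y$. So the mean of $\rho(y-x)$ over $Y$ is at least $1/(2qbD)$. Apply Remark~\ref{rem:av} and Proposition~\ref{prop:global}(a).
\end{proof}

\begin{lemma}\label{lem:degenerate}
There is an injection $z\mapsto t_z$ from the set of degenerate elements into $A(\Omega(P))_\tors$ such that more than half of the points of $Gt_z$ have the form $\tau x-x$ with $\tau\in I$ and $x\in X$.
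\end{lemma}

\begin{proof}
Let $z$ be degenerate. Since $G$ is transitive on $X$ and commutes with $z$, there is a torsion point $t_z$ with $P+t_z\in zHP$. It is unique because $P$ is reduced, and so it is fixed by the stabilizer of $P$. It determines $z$ because $\Gamma$ acts freely on the blocks. For $x=\gamma P$, the only point of $zHx$ that differs from $x$ by torsion is $x+\gamma t_z$. The last assertion is therefore a restatement of degeneracy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bad}]
Take $\Omega=\Kab\Kv$. By Lemma~\ref{lem:reduced} we may assume that $P$ is reduced. If $z$ is degenerate, more than half of the conjugates of $t_z$ lie in $U$, by Lemma~\ref{lem:inertia}(a). Proposition~\ref{prop:global}(b) then bounds the order of $t_z$. Hence the number of degenerate elements is at most a constant $b$.

If $\#\Gamma>qb$, Proposition~\ref{prop:wild} gives $\hhat(P)\gg(D\log3D)^{-2-1/g}$. This suffices, since $2+1/g\le(4g+2)/(g+1)$.

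Suppose that $\#\Gamma\le qb$. The closed subgroup $IH$ is normal in $G$ and contains $I$, so its fixed field lies in $\Kv$. Therefore
\[
 [\Kv(P):\Kv]\le\#(IHP)=D\,\#\Gamma\le qbD,
\]
and Theorem~\ref{thm:unram} completes the proof.
\end{proof}

\section{Completion of the proof: good reduction everywhere}\label{sec:good}

Theorem~\ref{thm:bad} implies $\hhat(P)\gg D^{-4}$ when $A$ has a place of bad reduction. By Proposition~\ref{prop:red}, it remains to prove the next result.

\begin{theorem}\label{thm:good}
Suppose that $A$ has good reduction everywhere. Let $P$ be a nontorsion point of degree $D$ over $\Kab$.
\begin{enumerate}
\item[\upshape(a)] If $A$ has complex multiplication, then $\hhat(P)\gg(D\log3D)^{-2-1/g}$.
\item[\upshape(b)] Otherwise, $\hhat(P)\gg_\e D^{-4g-2-\e}$ for every $\e>0$.
\end{enumerate}
\end{theorem}

We keep the notation of Section~\ref{sec:ab} with $\Omega=\Kab$, and by Lemma~\ref{lem:reduced} we take $P$ reduced. When $\Gamma$ is small, Frobenius takes over the role of Theorem~\ref{thm:unram}. Put $m=1$ if $A$ has complex multiplication, and $m=2g$ otherwise.

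\begin{proposition}\label{prop:frob}
With a constant independent of $v$,
\[
 \hhat(P)\gg q^{-2g}\,\mu\Bigl(\frac1{2D^m\,\#\Gamma}\Bigr)^{2+1/g}.
\]
\end{proposition}

\begin{proof}
Let $\sigma\in\Gal(\Kbar_v/K_v)$ be a Frobenius element. We define a polynomial $\Phi(T)=\sum_{j=0}^ma_jT^j$ as follows. In the non-CM case it is the characteristic polynomial of the Frobenius endomorphism of the reduction of $A$. In the CM case that endomorphism lifts to some $\alpha\in\End_K(A)$ with $\alpha\bar\alpha=q$ (see \cite{ST}), and we take $\Phi=T-\alpha$.

In both cases $\Phi(\sigma)$ maps $A(\Kbar_v)$ into $\Uhat$, and $\hhat(a_jx)\ll q^{2g}\hhat(x)$. Moreover, $\Phi(\sigma)x$ is nontorsion if $x\in A(\Kbar)$ is nontorsion. In the non-CM case this is \cite[Theorem~4.1(c)]{BS}, applied to the multiples of $x$. In the CM case it follows from $\hhat(\sigma x)=\hhat(x)$ and $\hhat(\alpha x)=q\hhat(x)$.

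Since $G/H$ is abelian, the set
\[
 Y'=\{(x_0,\dots,x_m):x_0\in X,\ x_j\in\sigma^jHx_0\}
\]
is stable under $G$. It has $D^m\#X$ elements. Put $\iota(x_0,\dots,x_m)=\sum a_jx_j$, and let $Y\subset Y'$ be the subset on which $\iota$ is nontorsion.

Fix $x\in X$, let $e=\#Ix$, and consider the $e/\#\Gamma$ tuples
\[
 (y,\sigma x,\dots,\sigma^mx)\in Y',\qquad y\in Ix\cap Hx.
\]
As $P$ is reduced and $a_0$ is an isogeny, at most one of them lies outside $Y$. The one with $y=x$ lies in $Y$. So at least half of them lie in $Y$.

We claim that $\iota$ maps each of these tuples into the group $W=\{\lambda\ge1/e\}$, which is stable under $\Gal(\Kbar_v/K_v)$ and under $\End_K(A)$. By Hensel's lemma there is a point $x'\in A(k)$ with the same reduction as $x$, and then $x-x'\in W$. So $y-x'$ and the points $\sigma^jx-\sigma^jx'$ lie in $W$. Since $\Phi(\sigma)x'\in\Uhat\cap A(k)\subset W$, the claim follows.

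Distinct points $x$ give distinct tuples, so the sum of $\rho\circ\iota$ over $Y$ is at least $\#X/(2\,\#\Gamma)$. By Remark~\ref{rem:av}, some $Q\in\iota(Y)$ has $\Av_Q\rho\ge1/(2D^m\#\Gamma)$. Since $\hhat(Q)\ll q^{2g}\hhat(P)$, Proposition~\ref{prop:global}(a) gives the result.
\end{proof}

Propositions~\ref{prop:wild} and~\ref{prop:frob} together show that, if at most $b$ elements of $\Gamma$ are degenerate, then
\begin{equation}\label{eq:both}
 \hhat(P)\gg q^{-2g}\,\mu\Bigl(\frac1{2qbD^m}\Bigr)^{2+1/g}.
\end{equation}
We have only to find a place $v$ for which $q$ and $b$ are small.

\begin{proof}[Proof of Theorem~\ref{thm:good}]
(a) We use three standard facts, for which see \cite[Theorems~5.2, 9.1 and~9.2]{BS}. First, we can fix a place $v$ of ordinary reduction with $K_v=\QQ_p$ and $p$ odd. Second, $\Uhat_\tors$ is then a divisible $p$-group on which $I$ acts through the cyclotomic character $\chi_p$. Third, $A_\tors\subset A(\Kab)$.

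By the local Kronecker--Weber theorem, $\chi_p$ identifies $\Gamma$ with a quotient of $\ZZ_p^\times\cong\ZZ/(p-1)\times\ZZ_p$. Among all reduced points with the same height and the same degree over $\Kab$, choose $P$ so that the $p$-part of $\#\Gamma(P)$ is least. We claim that every degenerate element has order prime to $p$.

Suppose that $z$ is degenerate and has order divisible by $p$. There are $x\in X$ and $\tau\in I$ above $z$ such that $\tau x-x$ is torsion. This point lies in $\Uhat$ by Lemma~\ref{lem:inertia}(b). As $\chi_p(\tau)\ne1$, we can write $\tau x-x=\tau t-t$ with $t\in\Uhat_\tors$. Since $t\in A(\Kab)$, the point $x-t$ is reduced and has the same height and degree as $P$. It is fixed by $\tau$. So the $\ZZ_p$-component of $\chi_p(\tau)$ is trivial in $\Gamma(x-t)$ but not in $\Gamma(P)$. The closed subgroups of $\ZZ_p$ form a chain, so this contradicts the choice of $P$.

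Thus \eqref{eq:both} holds with $b=p-1$ and $m=1$, which proves (a).

(b) By Serre's independence theorem \cite{Se2}, after a finite extension of $K$ the image of $G$ in $\prod_p\Aut(T_pA)$ is the product of its projections. We make this extension at the outset, as Proposition~\ref{prop:red} allows. The image of $H$, the closed commutator subgroup of $G$, is then also the product of its projections. By Zarhin's theorem \cite{Za}, the group $A(\Kab)_\tors$ is finite.

Suppose that $A(\Kab(P))$ contains points of $n$ distinct prime orders, none of which divides $\#A(\Kab)_\tors$. Each of these points is moved by $H$, so the $H$-orbit of their sum has at least $2^n$ elements. Hence $2^n\le D$. There is consequently a prime $p\ll(\log3D)^2$ with $A(\Kab(P))[p]=0$. Let $v$ be a place above it, so that $q\ll_\e D^\e$ for every $\e>0$.

If $z$ is degenerate, then Lemmas~\ref{lem:degenerate} and~\ref{lem:inertia}(b) show that $t_z$ has a conjugate in $\Uhat$. So $t_z$ has $p$-power order, and therefore $t_z=0$. Thus \eqref{eq:both} holds with $b=1$ and $m=2g$. Since $2g(2+1/g)=4g+2$, this proves (b), and with it Theorem~\ref{thm:main}.
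\end{proof}

We close by showing how little is missing for exceptional varieties when the degree is taken over $K$. One ramified prime already gives an absolute exponent.

\begin{proposition}\label{prop:abs}
Suppose that $A/K$ is geometrically simple and has good reduction everywhere. Let $P\in A(\Kbar)$ and $D=[K(P):K]$. If $K(nP)/K$ is ramified at some finite place for every $n\ge1$, then
\[
 \hhat(P)\gg(D^2\log3D)^{-2-1/g}.
\]
\end{proposition}

\begin{proof}
Take $n$ to annihilate every torsion point that is a difference of two conjugates of $P$. The hypothesis then provides a finite place $v$ and a point $x\in GP$ such that $Ix$ meets at least two classes modulo torsion. Put $e=\#Ix\ge2$. The group $I$ permutes these classes transitively, so at least $e^2/2$ ordered pairs in $Ix$ have nontorsion difference. By Lemma~\ref{lem:inertia}(b), each such difference has $\rho\ge1/e$. The set of all pairs in $GP$ with nontorsion difference is stable under $G$ and has at most $D^2$ elements. Remark~\ref{rem:av} therefore gives a nontorsion difference $Q$ with $\Av_Q\rho\ge1/D^2$, and Proposition~\ref{prop:global}(a) applies.
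\end{proof}

\end{document}
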